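# RoCK blocks of Schur algebras and of basic 2-representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kleshchev–Muth conjecture that RoCK blocks of $q$-Schur algebras are Morita equivalent to extended zigzag Schur algebras, for every field and every weight. We prove the Cautis–Licata conjecture on level one cyclotomic KLR algebras in all affine ADE types, in a form valid over $\mathbb Z$. We also determine the RoCK blocks of symmetric groups and Schur algebras over $\mathbb Z_p$, with no restriction on the defect.

## 1. Introduction

Cautis and Licata [CL] categorified the Frenkel–Kac–Segal construction of the basic representation using wreath products of zigzag algebras. The same representation is categorified by level one cyclotomic KLR algebras, which in type $A$ are blocks of symmetric groups and Hecke algebras. The last section of [CL] conjectures that, for every $d$, some cyclotomic KLR algebra of weight $w\Lambda_0-d\delta$ over $\mathbb C$ is Morita equivalent to the $d$-th wreath product.

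This is a characteristic zero instance of Turner's programme [T1]: a RoCK block of weight $d$ should be built from a block of weight one, even when $d!$ is not invertible. We carry this out in three settings.

Let $J$ be the vertex set of a finite ADE diagram. The *zigzag algebra* $Z$ has a $\mathbb Z$-basis consisting of orthogonal idempotents $e_i$, elements $a_{ij}\in e_iZe_j$ of degree 1 for adjacent $i\sim j$, and elements $c_i\in e_iZe_i$ of degree 2. The only nonzero products of basis elements of positive degree are $a_{ij}a_{ji}=c_i$. For $\ell\ge2$, the *extended zigzag algebra* $Z^+$ is the zigzag algebra of type $A_\ell$ modulo $c_\ell$. Both are superalgebras, by degree. The generalized Schur algebra $T^A(n,d)$ of a superalgebra $A$ is recalled in §2. Throughout, $n\ge d\ge1$.

### Previous results

- Chuang and Kessar [CK] described RoCK blocks of symmetric groups by wreath products when $d<p$. For Schur algebras, wreath product descriptions were obtained in cases where $d!$ is invertible [CT, CM].
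- Evseev and Kleshchev [EK2], building on [Ev, KM1], proved Turner's conjecture for Hecke algebras. This is Theorem A below in type $A$. Their integral form is the KLR algebra, so their theorem describes $\mathbb F_p\mathfrak S_r$ but not $\mathbb Z_p\mathfrak S_r$.
- Turner conjectured descriptions for Schur algebras [T1, Conjecture 178] and over discrete valuation rings [T2]. Kleshchev and Muth formulated the Schur algebra conjecture in terms of $T^{Z^+}(n,d)$ [KM3, Conjecture 7.58] and proved that this algebra is quasi-hereditary. Its Ringel self-duality [KW] was further evidence.

### New results

Let $\mathfrak g$ be the untwisted affine Lie algebra with vertices $\{0\}\cup J$ and null root $\delta$. Let $\Lambda$ be a dominant weight of level one and put $V=V(\Lambda)$. Write $H(\Lambda-\beta)$ for the cyclotomic KLR algebra $R^\Lambda_\beta$ over $\mathbb Z$, with the parameters of §3.

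**Theorem A.** *Let $\varpi$ be a Weyl conjugate of $\Lambda$ with $(\varpi,\alpha_i)\le 1-d$ for all $i\in J$. Then $H(\varpi-d\delta)$ is graded Morita equivalent to $T^Z(n,d)$. Over a field in which $d!\neq0$, it is Morita equivalent to the super wreath product $Z^{\otimes d}\rtimes\mathfrak S_d$.*

Such $\varpi$ exist for every $d$. The algebra $B'_\Gamma$ of [CL] is $Z\otimes\mathbb C$ after rescaling arrows, since the diagram is a tree. Thus Theorem A proves the Cautis–Licata conjecture.

Call an $\ell$-core *$d$-RoCK* if it has an abacus display on runners $1,\dots,\ell$ in which each runner has at least $d-1$ more beads than the preceding one.

**Theorem B.** *Let $\mathbb F$ be any field and let $q\in\mathbb F^\times$ have quantum characteristic $2\le \ell<\infty$. A block of weight $d$ with $d$-RoCK core of the $q$-Schur algebra $S_q(N,r)$, $N\ge r$, is Morita equivalent to $T^{Z^+}(n,d)\otimes\mathbb F$.*

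This is the Kleshchev–Muth conjecture. It includes the classical Schur algebras in every positive characteristic.

**Theorem C.** *Let $p$ be any prime and $\rho$ a $d$-RoCK $p$-core. Let $A$ and $A^+$ be the basic algebras over $\mathbb Z_p$ of the weight one blocks with core $\rho$ of the symmetric group algebra and of the Schur algebra ($N\ge r$). Number the vertices along the Brauer line, and give the $(i,j)$ component parity $i-j$. Then the weight $d$ blocks with core $\rho$ over $\mathbb Z_p$ are Morita equivalent to $T^A(n,d)$ and $T^{A^+}(n,d)$ respectively.*

By [CR], Theorems A and B describe all level one cyclotomic KLR algebras of these types with these parameters, and all blocks of these $q$-Schur algebras, up to derived equivalence over a field. We do not compare our algebras with Turner's original candidates for Theorems B and C. Nor do we identify the vertex operator complexes of [CL] with KLR functors.

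The proof of Theorem A follows the plan of [EK2]: Gelfand–Graev projectives, a map to a generalized Schur algebra, and maximality of a symmetric lattice. We replace their type $A$ computations by the Frenkel–Kac construction and a leading term argument. For Theorem B, we identify the most dominant Young modules with tilting modules for a classical Schur algebra, in the spirit of [Er], and obtain the others by induction. Theorem C follows by a graded deformation.

Modules are right modules, and $|w|$ is the length of a permutation $w$.

## 2. Generalized Schur algebras

Let $A$ be a superalgebra over $\mathbb Z$, $\mathbb Z[\hbar]$ or $\mathbb Z_p$, with orthogonal even idempotents $e_i$ summing to 1. We call the indices $i$ *colours*. Suppose $A$ has a finite homogeneous basis that contains the $e_i$ and consists of elements of the spaces $e_iAe_j$.

Put $M=M_n(A)$. We call a basis element $aE_{rs}$ a *strand* from $s$ to $r$ labelled $a$. It is *trivial* if $a$ is some $e_i$.

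The algebra $S^A(n,d)=(M^{\otimes d})^{\mathfrak S_d}$, formed with Koszul signs, has a basis of signed orbit sums $\xi_B$. Here $B$ runs over multisets of $d$ strands with no odd strand repeated. Put
$$\eta_B=\xi_B\prod_{b\text{ nontrivial}}(\text{multiplicity of $b$ in $B$})!\,.$$
The $\eta_B$ span a subalgebra $T^A(n,d)$ [KM2]. Let $S^0$ be the subalgebra spanned by those with only trivial strands.

For the shuffle product $\star$ we have $\eta_B=\pm\xi_{B'}\star b_1\star\dots\star b_l$, where $B'$ is the trivial part of $B$ and the $b_k$ are the remaining strands. So the algebras $T^A$ are closed under $\star$. Expanding the shuffles gives
$$(x\star y)(x'\star y')=\pm\,xx'\star yy' \tag{2.1}$$
whenever the indices at which $x$ starts or $x'$ ends are disjoint from those at which $y$ starts or $y'$ ends.

A *coloured composition* of $d$ is a sequence $\lambda$ of parts $(m_r,i_r)$ with $m_r>0$ and $\sum m_r=d$. Taking $m_r$ copies of each $e_{i_r}E_{rr}$ gives an idempotent $\xi_\lambda$. Set
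$$T^A(\lambda,\mu)=\xi_\lambda T^A(n,d)\xi_\mu,\qquad T^A_d=\bigoplus_{\lambda,\mu}T^A(\lambda,\mu),$$
and define $S^A_d$ and $S^0_d$ likewise. Renumbering indices shows that $T^A_d$ is Morita equivalent to $T^A(n,d)$, and that reordering parts gives conjugate idempotents. We regard $T^A(\lambda,\mu)$ as morphisms $\mu\to\lambda$. They are concatenated by applying $\star$ on disjoint indices.

Counting multisets, the rank of $T^A(\lambda,\mu)$ is the coefficient of $x^\lambda y^\mu$ in
$$\prod_{r,s}K_{i_rj_s}(x_ry_s),\qquad K_{ij}(u)=\frac{(1+u)^{\operatorname{rk}(e_iAe_j)_{\rm odd}}}{(1-u)^{\operatorname{rk}(e_iAe_j)_{\rm even}}}, \tag{2.2}$$
where $i_r$ and $j_s$ are the colours of $\lambda$ and $\mu$.

Let $W=A^{\otimes d}\rtimes\mathfrak S_d$ be the super wreath product, and write $a[k]$ for $a$ in position $k$. Put $e_\lambda=\bigotimes_r e_{i_r}^{\otimes m_r}$ and $x_\lambda=e_\lambda\sum_{w\in\mathfrak S_\lambda}w$. We have $S^A(n,d)=\operatorname{End}_W((A^n)^{\otimes d})$ and $\xi_\lambda(A^n)^{\otimes d}\cong x_\lambda W$; see [EK1]. Hence
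$$S^A_d=\operatorname{End}_W\Big(\bigoplus_\lambda x_\lambda W\Big). \tag{2.3}$$
Evaluation at $x_\mu$ identifies $\xi_\lambda S^0\xi_\mu$ with the span of the sums over colour-preserving double cosets $\mathfrak S_\lambda w\mathfrak S_\mu$.

Call a morphism *thin* if it is a single strand $a$ on one part of size one, and the identity on the other parts. Under (2.3) it is left multiplication by some $a[k]$.

The next lemma is known [EK1, KM2]. We include its short proof.

**Lemma 2.1.**

(a) *$T^A_d$ is generated by $S^0_d$ and the thin morphisms.*

(b) *$T^Z_d\otimes\mathbb Q$ has a trace $\operatorname{tr}$, supported in the top degree $2d$, for which $T^Z_d$ is a self-dual lattice.*

*Proof.* (a) Factor $\xi_{B'}\star b_1\star\dots\star b_l$ using (2.1). First split off the starting points of the $b_k$ as $l$ new parts of size one. Then apply their labels to these parts. Finally apply $\xi_{B'}$ to the old parts, and send the new parts to the ends of the $b_k$. The first and last factors lie in $S^0_d$.

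(b) Let $t$ be the trace on $M$ taking each $c_iE_{rr}$ to 1 and all other strands to 0. Put $\operatorname{tr}=t^{\otimes d}/d!$. Let $*$ exchange $e_iE_{rs}\leftrightarrow c_iE_{sr}$ and $a_{ij}E_{rs}\leftrightarrow a_{ji}E_{sr}$. Then $\operatorname{tr}(\xi_B\xi_{B'})$ vanishes unless $B'=B^*$, when it is $\pm1/|\operatorname{Stab}B|$. The factorials in $\eta_B$ and $\eta_{B^*}$ multiply to $|\operatorname{Stab}B|$. ∎

## 3. Cited results on KLR algebras

The KLR algebra $R_\beta$ has generators $1_{\mathbf j},y_r,\psi_r$. For adjacent vertices we take $Q_{ij}(u,v)=\pm(u-v)$, with signs given by an orientation. In type $A_1^{(1)}$ we take $Q_{01}=-(u-v)^2$. Let $\Phi^+$ be the set of finite positive roots and $h$ the height of $\delta$.

**(K1)** [KL] For any choice of reduced expressions, the elements $\psi_gy^a1_{\mathbf j}$ form a basis. Those with $|g|<L$ span all products with fewer than $L$ crossings. Two choices of $\psi_g$ differ by terms with fewer than $|g|$ crossings.

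**(K2)** [KK] The algebras $H(\zeta)$ are free of finite rank, and the induction functors $F_i$ are exact. Over any field, the rational Grothendieck group of projectives is $V$. The functor $F_i$ acts as the Chevalley generator $\mathsf f_i$, and $\dim\operatorname{Hom}$ is the contravariant form. Over any field, $H(\zeta)$ is a symmetric algebra [SVV].

Call a word of weight $d\delta$ *admissible* if every prefix has weight a sum of positive roots of the forms $k\delta$ and $k\delta-\alpha$, and every suffix has weight a sum of positive roots of the forms $k\delta$ and $k\delta+\alpha$, with $\alpha\in\Phi^+$. The *semicuspidal algebra* $C_d$ is the quotient of $R_{d\delta}$ by the idempotents of inadmissible words.

**(K3)** [Kl] Over $\mathbb C$, a simple graded $R_{d\delta}$-module that is not a $C_d$-module contains a word with a prefix of weight $\alpha+k\delta$, where $\alpha\in\Phi^+$ and $0\le k<d$. This is the first root in its root partition.

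**(K4)** [KM1, Theorem A and its construction] For $i\in J$ there are words $\mathbf b^i=b_1\cdots b_h$ of weight $\delta$, with $b_1=0$ and $b_h=i$, whose proper nonempty prefixes have real roots as weights. For $\mathbf i\in J^d$ put $e_{\mathbf i}=1_{\mathbf b^{i_1}\cdots\mathbf b^{i_d}}$, and let $\varepsilon=\sum e_{\mathbf i}$. Over $\mathbb Z$, the algebra $\varepsilon C_d\varepsilon$ is the affine zigzag algebra
$$Z[z]^{\otimes d}\otimes\mathbb Z\mathfrak S_d,\qquad \deg z=2 .$$
It contains the ordinary wreath product $Z\wr\mathfrak S_d$, and $s_kz[k]-z[k+1]s_k\in Z^{\otimes d}$. The generators are local: $a[k]$ comes from $R_\delta$ on the $k$-th block of $h$ letters, and $s_k$ comes from $R_{2\delta}$ on blocks $k,k+1$.

## 4. Proof of Theorem A

Put $H_m=H(\varpi-m\delta)$. Everything proved below for $d$ also holds for $m\le d$.

All weights $\zeta$ of $V$ satisfy $(\zeta,\zeta)\le(\varpi,\varpi)$. Since $(\varpi,\alpha+k\delta)\le0$ for $\alpha\in\Phi^+$ and $k<d$,
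$$\varpi-\alpha-k\delta\ \text{ is not a weight for }\alpha\in\Phi^+,\ k<d. \tag{4.1}$$

### 4.1. A projective generator

The extremal vector $v\in V_\varpi$ is a monomial in divided powers applied to the highest weight vector, and has norm 1. The corresponding divided power idempotent $f\in H_0$ therefore satisfies $fH_0f=\mathbb Z$.

Given a coloured composition $\lambda$, replace each part $(m,i)$ by the word $b_1^m\cdots b_h^m$, where $\mathbf b^i=b_1\cdots b_h$. Call the resulting word $\mathbf j_\lambda$. Let $U_\lambda$ be the Young subgroup preserving each run $b_t^m$, and put $\psi_\lambda=\psi_w1_{\mathbf j_\lambda}$ for its longest element $w$.

The functor $F_\lambda=-\otimes(1\otimes\psi_\lambda)H$ is the corresponding composite of divided powers $F_{b_t}^{(m)}$. Define projective $H_d$-modules
$$G_\lambda=F_\lambda(fH_0),\qquad G=G^{(d)}=\bigoplus_\lambda G_\lambda,\qquad P=P^{(d)}=(f\otimes\varepsilon)H_d .$$
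Thus $F_\kappa G_\lambda=G_{\lambda\kappa}$, and $P$ is the sum of the $G_\lambda$ whose parts all have size one.

**Lemma 4.1.** *There are signs $\epsilon_i$ such that, for $k+m\le d$, the functor $F_{(m,i)}$ acts on $V_{\varpi-k\delta}$ as the coefficient of $z^m$ in*
$$g_i(z)=\exp\sum_{r\ge1}\frac{(\epsilon_iz)^r}{r}\,\mathsf h_it^{-r}.$$
*Moreover $\operatorname{rk}\operatorname{Hom}(G_\mu,G_\lambda)=\operatorname{rk}T^Z(\lambda,\mu)$, and $G$ is a projective generator.*

*Proof.* Let $u\in V_{\varpi-k\delta}$ and $m\geq1$. By (4.1), $\mathsf f_ju=0$ for $j\in J$. If $[\mathsf f_j,X]$ commutes with $\mathsf f_j$ and $X$, it follows that $\mathsf f_j^{(m)}X^{(m)}u=[\mathsf f_j,X]^{(m)}u$. Applying this along the prefixes of $\mathbf b^i$ gives
$$\mathsf f_{b_h}^{(m)}\cdots\mathsf f_{b_1}^{(m)}u=\mathsf f_i^{(m)}(\pm\mathsf e_it^{-1})^{(m)}u .$$
Garland's identity [Ga] says that $\mathsf f_i^{(m)}(\mathsf e_it^{-1})^{(m)}$ equals the coefficient of $z^m$ in $\exp\sum_r(-z)^r\mathsf h_it^{-r}/r$, modulo the left ideal generated by the $\mathsf f_it^{-r}$ with $0\le r<m$. These elements kill $u$ by (4.1). This proves the first claim.

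Write $g_\lambda v$ for the class of $G_\lambda$. The Heisenberg relations give
$$\Big\langle\prod_r g_{i_r}(x_r)v,\ \prod_s g_{j_s}(y_s)v\Big\rangle=\prod_{r,s}(1-\epsilon_{i_r}\epsilon_{j_s}x_ry_s)^{-(\alpha_{i_r},\alpha_{j_s})}.$$
Ranks are nonnegative, so $\epsilon_i\epsilon_j=-1$ for $i\sim j$. The right side is then (2.2).

By the Frenkel–Kac construction [FK], the $g_\lambda v$ span $V_{\varpi-d\delta}$. So over any field every indecomposable projective is a summand of $G$. Hence $G$ is a generator over $\mathbb Z$. ∎

**Lemma 4.2.** *The map $x\mapsto f\otimes x$ induces an isomorphism $Z\wr\mathfrak S_d\to\operatorname{End}(P)$.*

*Proof.* We first show that $R_{d\delta}\to(f\otimes1)H_d(f\otimes1)$ is onto. Apply (K1) with the double cosets of the two-block parabolic subgroup. A nontrivial minimal representative exchanges a suffix of the first block with a prefix of the second, and these must have the same weight $\gamma\ne0$. Its contribution vanishes unless both $\varpi\pm\gamma$ are weights. That would force $(\gamma,\gamma)=(\varpi,\gamma)=0$, and so $\gamma=0$. Since $fH_0f=\mathbb Z$, surjectivity follows.

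By (K3), (4.1) and torsion-freeness, the map factors through $C_d$. So $X_d=\operatorname{End}(P^{(d)})$ is a graded quotient of the algebra in (K4). By Lemma 4.1 it has the same rank as $Z\wr\mathfrak S_d$.

Suppose $|J|>1$ and reduce $X_1$ modulo any prime. For $i\sim j$ the space $e_iX_1e_j$ is one-dimensional and is spanned by the $a_{ij}z^k$, hence by $a_{ij}$. Since the reduction is symmetric, $c_i=a_{ij}a_{ji}$ is nonzero in it. Thus $Z\to X_1$ is injective modulo every prime, and is therefore an isomorphism. The case $|J|=1$ of this statement is proved independently in §6.1.

It follows that $z[1]$ lies in the image of $Z\wr\mathfrak S_d$. By (K4), so does every $z[k]$. The map is thus onto, and the ranks agree. ∎

The simple modules of $(Z\wr\mathfrak S_d)\otimes\mathbb Q$ are indexed by $J$-multipartitions of $d$, whose number is $\dim V_{\varpi-d\delta}$. So $P\otimes\mathbb Q$ is also a projective generator.

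### 4.2. Leading terms

For $w\in\mathfrak S_d$, let $\hat w\in\mathfrak S_{dh}$ be the corresponding permutation of blocks of size $h$. Then $|\hat w|=h^2|w|$, and $\psi_{\hat w}\varepsilon$ has degree zero.

**Lemma 4.3.** *For any reduced expression of $\hat w$, in $C_d$ we have*
$$\psi_{\hat w}e_{\mathbf i}\in\pm we_{\mathbf i}+\sum_{|w'|<|w|}\mathbb Z\,w'e_{\mathbf i}.$$

*Proof.* Let $\chi$ be the linear form with $\chi(\delta)=0$ and $\chi(\alpha_i)=1$ for $i\in J$. If an admissible word is a concatenation of blocks of weight $\delta$, then $\chi<0$ on every proper nonempty prefix of a block.

Consider a nonzero element $\varepsilon\psi_u\psi_x\psi_{u'}y^a\varepsilon$, where $u,u'\in(\mathfrak S_h)^d$ and $x$ is minimal in its double coset. The first block of the target of $x$ has weight $\delta$ and is made of prefixes of source blocks. Applying $\chi$ shows that it is one whole source block. Inductively $x=\hat w'$ for some $w'$, and we may then take $u=1$.

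By (K1) and (K4), degree zero elements of $\varepsilon C_d\varepsilon$ with fewer than $h^2L$ crossings are therefore combinations of the $\psi_{\hat w'}e_{\mathbf i}$ with $|w'|<L$. We may write each $\psi_{\hat w'}$ as a product of $|w'|$ elements $\psi_{\hat s_k}$.

For $d=2$, this shows that the $e_{\mathbf i}$ and $\psi_{\hat s}e_{\mathbf i}$ span the degree zero part. Hence $\psi_{\hat s}e_{\mathbf i}\in\pm se_{\mathbf i}+\mathbb Ze_{\mathbf i}$. The lemma follows from locality and (K1). ∎

Let $u_\lambda$ be the shuffle which, on each part of $\lambda$, takes $(b_1\cdots b_h)^m$ to $b_1^m\cdots b_h^m$, keeping the $m$ copies of each $b_t$ in order. Define
$$\pi_\lambda=\psi_\lambda\psi_{u_\lambda}:P\to G_\lambda,\qquad \iota_\lambda=\psi_{u_\lambda^{-1}}:G_\lambda\to P$$
by left multiplication. Choose the reduced expressions part by part.

**Lemma 4.4.** *Let $w$ be the longest element of a colour-preserving double coset $\mathfrak S_\lambda w\mathfrak S_\mu$. There is a homogeneous map $\phi_w:G_\mu\to G_\lambda$ with $\iota_\lambda\phi_w\pi_\mu=\psi_{\hat w}e_\mu$ for some reduced expression of $\hat w$. If $\lambda=\mu$ and $w\in\mathfrak S_\lambda$, one can take $\phi_w=1$.*

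*Proof.* Put $g=u_\lambda\hat wu_\mu^{-1}$. Label the letters by pairs $(k,t)$, where $k$ is the source block and $1\le t\le h$. Letters in the same block never cross in the factorization $\hat w=u_\lambda^{-1}gu_\mu$. Consider $(k,t)$ and $(k',t')$ with $k<k'$.

If $wk<wk'$, maximality of $w$ puts these letters in different parts of both $\mu$ and $\lambda$, so they never cross.

If $wk>wk'$, they cross an odd number of times. They can cross in $u_\mu$ only if $t>t'$, and in $u_\lambda^{-1}$ only if $t<t'$. So they cross exactly once, and they do so in $g$ when $t=t'$.

Hence lengths add in the factorization, and $g$ is longest in $U_\lambda gU_\mu$.

Draw $g$ as follows. Begin with the longest element of $U_\mu$. Split its runs into bundles according to their target runs, and cross whole bundles. Finally reverse the order of the bundles in each target run. This is a reduced diagram, and $\psi_g1_{\mathbf j_\mu}\in R\psi_\mu$.

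A crossing inside a bundle slides through other strands with no error term, because the braid relation is exact on words $iij$ and $jii$. Sliding these crossings to the target shows that $\psi_g1_{\mathbf j_\mu}\in\psi_\lambda R$. So $\psi_\mu x\mapsto\psi_g1_{\mathbf j_\mu}x$ defines the required $\phi_w$. In the last case of the statement, $\psi_g1_{\mathbf j_\lambda}=\psi_\lambda$. ∎

**Lemma 4.5.** *After changing signs, $\operatorname{End}(P)$ is the super wreath product $W$ of $Z$, and $\iota_\lambda\pi_\lambda=x_\lambda$. Composition with $\iota_\lambda$ is an isomorphism $\operatorname{Hom}(P,G_\lambda)\to x_\lambda W$.*

*Proof.* Work first with the ordinary wreath product. The module $N=\operatorname{Hom}(P^{(m)},G_{(m,i)})\otimes\mathbb Q$ is projective over $(Z\wr\mathfrak S_m)_{\mathbb Q}$, hence over $Z_{\mathbb Q}^{\otimes m}$. By Lemma 4.1 it has the dimension vector of $(e_iZ)^{\otimes m}$.

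The Cartan matrix of $Z$ is conjugate by signs to the finite type Cartan matrix, so it is invertible. Thus $N$ restricts to $(e_iZ_{\mathbb Q})^{\otimes m}$, and its head is one-dimensional. Let transpositions act on the head by $\chi_{m,i}=\pm1$, and put
$$x_{(m,i)}=e_i^{\otimes m}\sum_w\chi_{m,i}^{|w|}\,w .$$

The element $\iota_{(m,i)}\pi_{(m,i)}$ lies in the degree zero part of the rational ideal generated by $x_{(m,i)}$, which is $\mathbb Qx_{(m,i)}$. By Lemmas 4.3 and 4.4, its leading coefficient is $\pm1$. After adjusting the sign of $\pi_{(m,i)}$, it equals $x_{(m,i)}$.

This identity has degree zero, so it holds already in $C_m$. By locality, $\iota_\lambda\pi_\lambda$ is the tensor product $x_\lambda$ of these twisted symmetrizers.

The image of $\operatorname{Hom}(P,G_\lambda)$ under $\iota_\lambda$ contains $x_\lambda(Z\wr\mathfrak S_d)$. This submodule is pure, because $e_\lambda(Z\wr\mathfrak S_d)$ is free over $\mathbb Z\mathfrak S_\lambda$. By Lemma 4.1 it has the same rank as $\operatorname{Hom}(P,G_\lambda)$. So $\iota_\lambda$ gives an isomorphism onto it. It follows that $\pi_\lambda\iota_\lambda=|\mathfrak S_\lambda|$.

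It remains to determine the signs. Let $m\ge2$ and $\mu=((2,j),(1,i),\dots,(1,i))$. The rank of $\operatorname{Hom}(G_\mu,G_{(m,i)})$ is $2^{m-2}$ times the dimension of the $\chi_{m,i}\chi_{2,j}$-eigenspace of the flip on $(e_iZ_{\mathbb Q}e_j)^{\otimes2}$. By Lemma 4.1, this dimension is 3 for $j=i$ and 0 for $j\sim i$. Hence $\chi_{m,i}=(-1)^{\bar i}$ for a bipartition $i\mapsto\bar i\in\mathbb Z/2$ of the diagram. If $d=1$, choose any bipartition.

Now multiply $s_ke_{\mathbf i}$ by $(-1)^{\bar i_k\bar i_{k+1}}$. For odd $a$, multiply $a[k]e_{\mathbf i}$ by $(-1)^{\bar i_1+\dots+\bar i_{k-1}}$. The new elements satisfy the relations of the super wreath product, and the $x_\lambda$ become those of §2. ∎

### 4.3. The endomorphism algebra

Grade $G_\lambda$ so that $\pi_\lambda$ and $\iota_\lambda$ have degree zero, and put $E=\operatorname{End}(G)$. By Lemma 4.5 and (2.3), the functor $\operatorname{Hom}(P,-)$ embeds $E$ in $S^Z_d$. A map $\phi:G_\mu\to G_\lambda$ goes to the map $x_\mu\mapsto\iota_\lambda\phi\pi_\mu$.

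By Lemmas 4.3 and 4.4, the images of the $\phi_w$ are unitriangular, up to sign, with respect to the double coset sums. So $E_0=S^0_d$. The thin morphisms lie in $E$ by locality. Lemma 2.1(a) now gives $T^Z_d\subseteq E$.

Write $\operatorname{tr}(E)=\frac1m\mathbb Z$, and suppose a prime $p$ divides $m$. Then $m\operatorname{tr}$ induces a nonzero trace on $E/pE$. This algebra has a symmetrizing form $t$ by (K2), so the trace equals $t(z\,\cdot)$ for a central element $z$.

The trace vanishes on $\operatorname{End}(P)=W\subseteq T^Z_d$, so $z$ acts as zero on $P/pP$. Its degree zero component $z_0$ is central and also acts as zero there. Hence $\iota_\lambda z_0\pi_\lambda=0$ for every $\lambda$. Double coset sums stay independent modulo $p$, so $z_0=0$. Then $z$ kills the top degree of $E/pE$, where the trace is supported. This is a contradiction.

Therefore $\operatorname{tr}(E)\subseteq\mathbb Z$, and Lemma 2.1(b) gives $E=T^Z_d$. If $d!$ is invertible, each $G_\lambda$ is a summand of $P$, so $P$ is a generator. This proves Theorem A. ∎

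The construction also gives $\iota_{\lambda\kappa}F_\kappa(\phi)\pi_{\mu\kappa}=(\iota_\lambda\phi\pi_\mu)\otimes x_\kappa$. In other words,
$$F_\kappa(\phi)=\phi\star\xi_\kappa. \tag{4.2}$$

## 5. Proof of Theorem B

Let $\rho$ be the core, with $n_r$ beads on runner $r$, and let $J=\{1,\dots,\ell-1\}$. Relabel residues cyclically so that $\mathsf f_i$ moves a bead from runner $i$ to runner $i+1$. The weight $\varpi$ of $\rho$ satisfies $(\varpi,\alpha_i)=n_i-n_{i+1}\le1-d$.

By [BK], $H_m\otimes\mathbb F$ is the Hecke algebra block with core $\rho$ and weight $m$, and $F_i$ is $i$-induction. In this section all algebras are tensored with $\mathbb F$. Write $T=T^Z$ and $T^+=T^{Z^+}$. Then $T_m=\xi T^+_m\xi$, where $\xi$ is the sum of the $\xi_\lambda$ that avoid the colour $\ell$.

### 5.1. Cited results on Young modules

Let $\mathcal F\supseteq V$ be the Fock space, with the partitions as orthonormal basis. We use the following standard facts [DJ, Do, Ma].

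**(Y1)** The indecomposable summands of the permutation modules $M^\sigma$ are the Young modules $Y^\sigma$. The module $Y^\sigma$ is a self-dual summand of $M^\sigma$, and lifts uniquely to a summand of the permutation lattice. The ordinary character $\operatorname{ch}Y^\sigma\in\mathcal F$ of the lift is $\sigma$ plus more dominant partitions in the same block. There is a Specht filtration of $Y^\sigma$ with these multiplicities.

**(Y2)** If $Y$ and $Y'$ are sums of Young modules, then $\dim\operatorname{Hom}(Y,Y')=\langle\operatorname{ch}Y,\operatorname{ch}Y'\rangle$. Also $F_iY$ is a sum of Young modules, with character $\mathsf f_i\operatorname{ch}Y$.

**(Y3)** A block of $S_q(N,r)$, $N\ge r$, is Morita equivalent to the endomorphism algebra of the sum of the Young modules in the corresponding Hecke block.

**(Y4)** Let $\mathfrak n_\sigma$ be the sign symmetrizer of the transposed partition $\sigma'$. The Murphy basis built from these elements is cellular, with the Specht modules $S^\sigma$ as cell modules. A downward closed set of cells spans the ideal generated by its $\mathfrak n_\sigma$. We have $M^\tau\mathfrak n_\sigma=0$ unless $\tau\trianglelefteq\sigma$. By [HM1, §§5–6], there is a homogeneous cellular basis with the same cell ideals and cell modules. Each of its elements lies in some $1_{\mathbf i}H1_{\mathbf j}$, and the words and degrees depend on $(\mathbb F,q)$ only through $\ell$.

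### 5.2. Characters

Identify a partition with core $\rho$ and quotient $(\sigma_1,\dots,\sigma_\ell)$ with the product of Schur functions $s^{(1)}_{\sigma_1}\cdots s^{(\ell)}_{\sigma_\ell}$ in $\ell$ alphabets. Let $\mathcal H^{(r)}(z)$ and $\mathcal E^{(r)}(z)$ be the generating series of complete and elementary symmetric functions in the $r$-th alphabet. In weights at most $d$,
$$g_i(z)=\mathcal H^{(i)}(z)\,\mathcal E^{(i+1)}(z). \tag{5.1}$$
This formula goes back to [LM, CT]. We derive it from Lemma 4.1.

The operator $E_{rr}t^{-k}$ moves a bead on runner $r$ from a row $x$ to row $x+k$, with a sign for each bead passed. Number rows from 0. If runner $s$ has weight $w_s$, its rows $<n_s-w_s$ are full and its rows $\ge n_s+w_s$ are empty. So $x<n_r+w_r$ and $x+k\ge n_r-w_r$.

Since $k+\sum w_s\le d$, the RoCK condition shows that the bead passes $k$ beads on each runner $s>r$ and none on runners $s<r$. By the Murnaghan–Nakayama rule, $E_{rr}t^{-k}$ is multiplication by $(-1)^{k(\ell-r)}p_k^{(r)}$. Substituting $\mathsf h_i=E_{ii}-E_{i+1,i+1}$ gives (5.1) up to $z\mapsto\pm z$. Positivity fixes the sign.

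Define $g_\ell(z)=\mathcal H^{(\ell)}(z)$. This defines $g_\lambda$ for compositions with colours $1,\dots,\ell$. Those of size $d$ span the weight $d$ block of $\mathcal F$. The Cauchy identities and (2.2) give
$$\langle g_\lambda,g_\mu\rangle=\dim T^+(\lambda,\mu). \tag{5.2}$$

### 5.3. The most dominant Young modules

Fix $1\le m\le d$. Let $\mathcal S_m$ be the part of $S^0_m$ in which all colours are $\ell-1$. It is the classical Schur algebra of degree $m$, up to Morita equivalence. It is also the quotient of $T_m$ by all positive degree elements and all other idempotents $\xi_\lambda$.

The last $m$ beads of $\rho$ lie on runner $\ell$. So $s_\sigma^{(\ell)}$ corresponds to the partition $\rho+\ell\sigma$. The set $\Pi=\{\rho+\ell\sigma:\sigma\vdash m\}$ is upward closed in its block. Indeed, a partition in the block dominating a member of $\Pi$ differs from $\rho$ only in its first $m$ rows. So only the last $m$ beads have moved, and they must remain on runner $\ell$.

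Let $\bar H$ be the quotient of $H_m$ by the cells outside $\Pi$.

**Lemma 5.1.** *Under Theorem A, $\bar H$ corresponds to the quotient $\mathcal S_m$ of $T_m$. The module $S^{\rho+\ell\sigma}$ corresponds to the Weyl module of highest weight $\sigma'$. The $Y^\tau$ with $\tau\in\Pi$ correspond to the indecomposable tilting $\mathcal S_m$-modules.*

*Proof.* Let $\bar T$ be the graded quotient of $T_m$ corresponding to $\bar H$, and put $N^\sigma=\operatorname{Hom}(G^{(m)},S^{\rho+\ell\sigma})$. By (5.1), $\dim N^\sigma\xi_\lambda=\langle g_\lambda,s^{(\ell)}_\sigma\rangle$. This is the Kostka number $K_{\sigma'\lambda}$ if all colours of $\lambda$ are $\ell-1$, and is zero otherwise.

So $N^\sigma$ has formal character $s_{\sigma'}$, the other idempotents vanish in $\bar T$, and
$$\dim\bar T=\sum_\sigma(\dim N^\sigma)^2=\dim\mathcal S_m .$$

First take $\mathbb F=\mathbb C$ and $q=e^{2\pi i/\ell}$. The subalgebra $\mathcal S_m$ is semisimple, and the $N^\sigma$ restrict to all of its simple modules. Hence $\mathcal S_m\to\bar T$ is injective, and therefore bijective. In particular, $\bar T$ is concentrated in degree zero.

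By (Y4), the graded dimension of $\bar T$ is independent of $(\mathbb F,q)$. So $\bar T$ is always concentrated in degree zero. Thus $\mathcal S_m\to\bar T$ is always onto, and is bijective by dimension.

The cellular algebra $\bar H$ now has as many simple modules as cells. It is therefore quasi-hereditary, with its cell modules as standard modules. The composition factors of the radical of $N^\sigma$ are heads of modules $N^\tau$ with $\tau\triangleright\sigma$. By induction, the head of $N^\sigma$ has highest weight $\sigma'$. So the order is the usual one for $\mathcal S_m$, and the $N^\sigma$ are its Weyl modules.

By (Y4) and upward closure, each $Y^\tau$ with $\tau\in\Pi$ is an $\bar H$-module. By (Y1) it is self-dual and has a standard filtration, so it is tilting. These modules are indecomposable and pairwise non-isomorphic. By counting, they are all the indecomposable tilting modules. ∎

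### 5.4. All Young modules

For a coloured composition $\lambda$ of $m\le d$ with colours $1,\dots,\ell$, let $\mathcal Y_\lambda$ be the $H_m$-module corresponding to the $T_m$-module $\xi_\lambda T_m^+\xi$.

**Lemma 5.2.** *$\mathcal Y_\lambda$ is a sum of Young modules, and $\operatorname{ch}\mathcal Y_\lambda=g_\lambda$.*

*Proof.* First suppose $\lambda=\nu$ has only the colour $\ell$. Every strand in $\xi_\nu T^+_m\xi$ has the odd label $a_{\ell,\ell-1}$. So this module is concentrated in one degree, and is the $\mathcal S_m$-module $\bigwedge^{\nu_1}\otimes\bigwedge^{\nu_2}\otimes\cdots$. It is tilting [Do], with formal character $\sum_\sigma K_{\sigma\nu}s_{\sigma'}$. By Lemma 5.1, $\mathcal Y_\nu$ is a sum of Young modules with character $\sum_\sigma K_{\sigma\nu}s_\sigma^{(\ell)}=g_\nu$.

In general we may assume that $\lambda$ has size $d$ and, after reordering, that $\lambda=\nu\kappa$. Here $\nu$ has colour $\ell$ and size $m$, and $\kappa$ avoids $\ell$. For $m=0$ put $\mathcal Y_\nu=fH_0$. By (Y2), $F_\kappa\mathcal Y_\nu$ is a sum of Young modules with character $g_\lambda$. We show that it is $\mathcal Y_\lambda$.

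By (4.2) and right exactness,
$$\operatorname{Hom}(G,F_\kappa\mathcal Y_\nu)=\xi_\nu T^+_m\xi\otimes_{T_m}\bigoplus_\mu\xi_{\mu\kappa}T_d .$$
Map this module to $\xi_\lambda T_d^+\xi$ by $\phi\otimes\theta\mapsto(\phi\star\xi_\kappa)\theta$.

A basis element of the target has the form $\pm b_1\star\dots\star b_m\star\eta$. The $b_k$ are the strands ending in $\nu$, all labelled $a_{\ell,\ell-1}$, and $\eta$ avoids the colour $\ell$. Factor each $b_k=b_k'b_k''$ through its own new part $(1,\ell-1)$, with $b_k''$ trivial. By (2.1), the basis element equals
$$\pm(b'_1\star\dots\star b'_m\star\xi_\kappa)(b''_1\star\dots\star b''_m\star\eta).$$
The second factor lies in $T_d$, so our map is onto. By (Y2) and (5.2), its source and target have the same dimension. ∎

**Lemma 5.3.** *The left action of $T_d^+$ on $T_d^+\xi$ is faithful.*

*Proof.* Write $\mu=\nu\kappa$ as above. Choose a basis element $\theta'$ joining $m$ parts $(1,\ell-1)$ to $\nu$ by strands labelled $a_{\ell,\ell-1}$. Put $\theta=\theta'\star\xi_\kappa\in\xi_\mu T_d^+\xi$.

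Let $\eta_B\in T^+(\lambda,\mu)$. The strands of $B$ that start in $\nu$ are labelled $e_\ell$ or $a_{\ell-1,\ell}$, so they contribute no factorials. Multiplying in $M^{\otimes d}$ gives
$$\eta_B\theta=\sum_{B'}\pm\eta_{B'} .$$
Here $B'$ runs once over the distinct multisets obtained by joining these strands to the strands of $\theta'$. Their labels become $a_{\ell,\ell-1}$ and $c_{\ell-1}$ respectively.

To check the coefficients, note that each pure tensor in the product determines its two factors. Also, the new strands start at different parts, so they contribute no factorials either.

The sum is nonempty, and each $B'$ determines $B$. So right multiplication by $\theta$ is injective in every characteristic. ∎

Put $\mathcal Y=\bigoplus_\lambda\mathcal Y_\lambda$, over all $\lambda$ of size $d$. Lemma 5.3 gives an injection $T_d^+\to\operatorname{End}(\mathcal Y)$. By Lemma 5.2, (Y2) and (5.2), the dimensions agree, so it is an isomorphism.

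The characters $g_\lambda$ span the block of $\mathcal F$. Hence every Young module in the block is a summand of $\mathcal Y$. Theorem B now follows from (Y3). ∎

## 6. Proof of Theorem C

Take $\ell=p$. Let $H^\hbar_m$ be the cyclotomic KLR algebra over $\mathbb Z[\hbar]$, with $\deg\hbar=2$, obtained by replacing one factor $u-v$ by $u-v+\hbar$. The modified factor belongs to the arrow from residue $p-1$ to residue $0$, in the original labelling. This algebra is free over $\mathbb Z[\hbar]$ by [KK], and reduces to $H_m$ at $\hbar=0$.

By [HM2, Theorem A], its specialization at $\hbar=p\in\mathbb Z_p$ is the corresponding block of $\mathbb Z_p\mathfrak S_r$. The isomorphism is compatible with induction and lifts a Brundan–Kleshchev isomorphism. On each word, it sends $y_k$ to the Jucys–Murphy element $L_k$ minus an integer.

Define $P^\hbar$, $G^\hbar$, $\iota_\lambda$ and $\pi_\lambda$ by the formulas of §4. The algebras $X_d^\hbar=\operatorname{End}(P^\hbar)$ and $E^\hbar=\operatorname{End}(G^\hbar)$ are graded free over $\mathbb Z[\hbar]$, with reductions $X_d$ and $E$.

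### 6.1. The remaining case of Lemma 4.2

Let $p=2$ and $\rho=(N,N-1,\dots,1)$. Write $y_1,y_2$ for the dots on the word $01$. Then $Z[z]=\mathbb Z[y_1,y_2]/(y_1-y_2)^2$ and $c=\pm(y_2-y_1)$. The graded quotient $X_1$ is free of rank two, so $X_1^\hbar$ has a basis $1,b$ with $\deg b=2$.

The two ordinary characters of the weight one block add a domino to the first row or the first column of $\rho$. On the specialization of $P^\hbar$, the last two Jucys–Murphy elements $(L,L')$ therefore have eigenvalues $\pm(N,N+1)$. In both cases $L=N(L'-L)$.

So the degree two element $y_1-N(y_2-y_1)$ specializes to a scalar, and its coefficient of $b$ is zero. Hence $y_1=N(y_2-y_1)$ in $X_1$. Thus $Z\to X_1$ is onto, and is bijective by rank. ∎

### 6.2. Symmetric groups

Put $A^\hbar=X_1^\hbar$. It has a homogeneous basis lifting that of $Z$, and it specializes to $A$. We claim that $X_d^\hbar=A^\hbar\wr\mathfrak S_d$.

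The algebras $X_d^\hbar$ and $X_d$ agree in degrees 0 and 1. In particular, $\mathfrak S_d$ lifts. Lift the generators $a$ of $Z$ to homogeneous elements of the deformed algebra $R_\delta$. These generators are the idempotents and arrows if $p>2$, and $c$ if $p=2$. By locality, the resulting operators $a[k]$ commute in different positions, and commute with $s_l$ for $l\ne k-1,k$.

It remains to check that $s_ka[k]s_k=a[k+1]$. For $p>2$ this relation has degree at most 1, so it holds.

For $p=2$, choose the sign of $c$ so that $Q_{01}=c(\hbar-c)$. By (4.1), a word with a prefix of weight $(k-1)\delta+\alpha_1$ vanishes. So the quadratic KLR relation gives $c[k]^2=\hbar c[k]$. Write
$$s_kc[k]s_k=c[k+1]+\hbar u,\qquad u=\sum_w u_ww\in\mathbb Z\mathfrak S_d .$$
Substitute this into the quadratic equation, divide by $\hbar$, and set $\hbar=0$. We get
$$\sum_wu_w\big(c[w(k+1)]+c[k+1]\big)w=0$$
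in $Z\wr\mathfrak S_d$. Hence $u=0$.

Induction gives a homomorphism $A^\hbar\to X_d^\hbar$ in the first position. The relations just checked extend it to $A^\hbar\wr\mathfrak S_d$. The extension is an isomorphism modulo $\hbar$, and hence an isomorphism. This proves the claim.

Make the sign changes of Lemma 4.5. The identities $\iota_\lambda\pi_\lambda=x_\lambda$ and $\pi_\lambda\iota_\lambda=|\mathfrak S_\lambda|$ have degree zero, so they persist. As in §4, they give an embedding $E^\hbar\to S^{A^\hbar}_d$ satisfying (4.2).

Its image contains $S_d^0$ and the thin morphisms. These generate $T^{A^\hbar}_d$ by Lemma 2.1(a). They generate $E^\hbar$ by Theorem A and the graded Nakayama lemma. So $E^\hbar=T^{A^\hbar}_d$. Specializing $\hbar=p$ proves the first assertion of Theorem C, since the specialized $G^\hbar$ is a generator modulo $p$.

### 6.3. Schur algebras

Work over $\mathbb Z_p$. We have $A^+=\operatorname{End}(P^{(1)}\oplus Y^{\rho+(p)})$. By §5 its reduction is $Z^+\otimes\mathbb F_p$. So it has a basis lifting that of $Z^+$, and we may arrange that $c_{p-1}=a_{p-1,p}a_{p,p-1}$. Let $\chi$ be the character of $A$ on the rank one module $\operatorname{Hom}(P^{(1)},Y^{\rho+(p)})$.

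Define lattices $\mathcal Y_\lambda$ from $\xi_\lambda T^{A^+}\xi$ as in §5.4. Suppose $\nu$ has colour $p$ and size $m$. Then $\xi_\nu T_m^{A^+}\xi$ is a tensor product of exterior powers, on which thin morphisms act through $\chi$. So $\mathcal Y_\nu$ reduces to the module of Lemma 5.2.

We claim that its ordinary constituents lie in $\Pi$. The first copy of $A$ acts on $\operatorname{Hom}(P^{(m)},\mathcal Y_\nu)$ through $\chi$. Suppose a constituent has nonempty quotient on runner $r$. By (5.1) and adjunction, the weight one character $s_{(1)}^{(r)}$ then occurs in this $A$-module. Since $\chi$ corresponds to $s^{(p)}_{(1)}$, we must have $r=p$.

Thus $\mathcal Y_\nu$ and the sum of Young lattices with the same reduction are both lattices over the integral cell quotient $\bar H$. Their common reduction is tilting, so it has no self-extensions over $\bar H/p\bar H$. A module without self-extensions has at most one lift. Hence $\mathcal Y_\nu$ is a sum of Young lattices.

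The rest of the proof of Lemma 5.2 uses only (2.1), (4.2) and ranks, so it applies over $\mathbb Z_p$. The proof of Lemma 5.3 also applies, and shows that $T_d^{A^+}\to\operatorname{End}(\bigoplus_\lambda\mathcal Y_\lambda)$ is injective modulo $p$. Both sides are free of the same rank, so the map is an isomorphism. Every Young lattice in the block occurs, as before. This proves Theorem C. ∎
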